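# Every extension of a symmetric group by a solvable group is a Galois group over ℚ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite group with a solvable normal subgroup $N$ such that $G/N$ is a symmetric group. We prove that $G$ is a Galois group over $\mathbb Q$. The extension need not be split or central. The same holds for infinitely many alternating quotients, including $A_5$. We also realise every finite group whose composition factors are alternating of degree $\ne6$ or cyclic, with no factor of order 3. The proof adapts the descent construction of Harpaz and Wittenberg to non-solvable groups.

## 1. Introduction

Throughout, an *extension of $\Gamma$ by $N$* is a finite group with normal subgroup $N$ and quotient $\Gamma$.

> **Problem.** Given a finite group $\Gamma$, is every extension of $\Gamma$ by a solvable group a Galois group over $\mathbb Q$?

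For solvable $\Gamma$ this is Shafarevich's theorem. To my knowledge it has been open for every non-solvable $\Gamma$, including $A_5$ and $S_5$.

### Previous results

- Split embedding problems with nilpotent kernel are properly solvable (Shafarevich; see [NSW, §9.6]). This reduces the problem to Frattini extensions, which do not split.
- Neukirch [Ne] reduced an embedding problem with solvable kernel $N$ to local conditions when $|N|$ is prime to the number of roots of unity in the given $\Gamma$-field. This forces $|N|$ to be odd.
- *Central* extensions of $S_n$ and $A_n$ were realised by Sonn, Kotlar–Schacher–Sonn, Feit, Mestre, Plans and others; see [KSS, Me, Pl].
- Matzat's method handles embedding problems whose kernel has only composition factors $A_n$ with $n\ge5$, $n\ne6$ [MM, Ch. IV].
- Harpaz and Wittenberg [HW] proved descent for rational points under supersolvable groups, and Demeio [De] extended it to solvable groups. These theorems do not allow descent under a non-solvable quotient.

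The difficulty is that the $\Gamma$-field must satisfy a condition at *every* ramified place, and must also avoid a global obstruction. A generic polynomial, such as the one given by the recent solution of Noether's problem for $A_n$ [No], controls only finitely many places fixed in advance. Linear patterns of primes were used to control all ramified primes in [KK, FKT, Kö], with applications to some central extensions. As noted in the appendix of [FKT], the $S_n$-fields constructed there already meet an obstruction at the real place for a double cover.

### New results

Put
$$\mathcal N=\{2^j+1: j\ge2\}\cup\{4\cdot3^j+1: j\ge1\}=\{5,9,13,17,33,37,\dots\}.$$

**Theorem A.** *Let $\Gamma$ be a finite direct product of symmetric groups, of any degrees, and of alternating groups $A_n$ with $n\in\mathcal N$. Every extension of $\Gamma$ by a solvable group is a Galois group over $\mathbb Q$.*

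**Theorem B.** *Let $G$ be a finite group with a normal subgroup $K$, each of whose composition factors is cyclic of order $\neq3$ or is $A_n$ with $n\ge5$, $n\ne6$. Suppose $G/K$ is one of the groups of Theorem A, for instance a solvable group. Then $G$ is a Galois group over $\mathbb Q$.*

**Theorem C.** *For every $n\ge5$, every extension of $A_n$ by a solvable group of order prime to 3 is a Galois group over $\mathbb Q$.*

**Complement.** *The groups in Theorems A and B are Galois groups over every number field. If the alternating factors of $\Gamma$ all have degree 5, 9 or 13, then any given finite set of places of $\mathbb Q$ can be made to split completely. In particular the field can then be taken totally real and tamely ramified.*

For example, suppose $G$ has exactly one non-abelian composition factor, counted with multiplicity, and that it is $A_5$. The quotient of $G$ by its solvable radical is $A_5$ or $S_5$, so $G$ is a Galois group over $\mathbb Q$. This includes all the groups in Fried's modular towers for $A_5$ [BF].

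We do not treat all extensions of $A_n$, $n\notin\mathcal N$, by solvable groups of order divisible by 3. We also do not obtain regular realisations over $\mathbb Q(t)$.

### Method

To descend along a cyclic group $\Gamma$ acting on a variety $Y$, Harpaz and Wittenberg embed $\Gamma$ in a torus $T$ and apply the fibration method to $(Y\times T)/\Gamma\to T/\Gamma$ [HW, §3.2]. We replace $T\to T/\Gamma$ by a family $V\to U$ of $\Gamma$-covers of the line with *rational branch points*. The fibration method then applies to $(Y\times V)/\Gamma$, first along the line and then along the parameter space.

Our families need not contain every $\Gamma$-torsor, so the Brauer–Manin set could a priori be empty. A single degenerate member, defined over $\mathbb Q((u))$, shows that it is not. This removes all local and global obstructions at once.

I took the idea of prescribing rational critical points from Kedlaya [Ke]. Rational branch points were combined with the Green–Tao–Ziegler theorem in [BS, KK]. The use of degenerate covers over Laurent series fields goes back to Harbater. The covers in §5 are related to those of [HR].

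## 2. Tools

Varieties are quasi-projective, and defined over $\mathbb Q$ unless stated otherwise. An *RC variety* is a smooth geometrically integral variety whose smooth compactifications are geometrically rationally connected. For such $X$, the unramified Brauer group $\mathrm{Br}_{\rm nr}(X)$ is finite modulo constants.

The *Brauer–Manin set* of $X$ is the subset of $\prod_vX(\mathbb Q_v)$ orthogonal to $\mathrm{Br}_{\rm nr}(X)$. We say $X$ *satisfies* (BM) if $X(\mathbb Q)$ is dense in this set. This is a birational invariant of RC varieties. A variety is *split* if it has a non-empty geometrically integral open subset.

We use two deep inputs. The first is, at the time of writing, a preprint.

**Theorem 2.1** (Demeio [De, Theorem 1.1]). *A homogeneous space of $\mathrm{SL}_r$ with finite solvable geometric stabilisers satisfies* (BM).

**Theorem 2.2.** *Let $Z$ be a smooth irreducible variety and $Z\to\mathbb A^d$ a dominant morphism with RC generic fibre. Suppose the fibres over the rational points of some dense open set satisfy* (BM). *Suppose also that one of the following holds:*

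1. *the fibre over every point of codimension 1 is split;*
2. *$d=1$, and the fibre over every closed point of degree $>1$ is split.*

*Then $Z$ is RC and satisfies* (BM).

Rational connectedness is [GHS, Corollary 1.3]. Case 1 is due to Harari; see [HW, Theorem 3.6]. Case 2 is [HW16, Theorem 1.6], applied to a smooth compactification of $Z$ over $\mathbb P^1$. It rests on Matthiesen's work [Ma] in additive combinatorics.

For a point $\xi\in\mathbb A^d$ of codimension 1 with residue field $\kappa$, write the completion of $\mathbb Q(\mathbb A^d)$ at $\xi$ as $\kappa((\pi))$. A *test field at $\xi$* is a field $\kappa'((\pi))$, where $\kappa'/\kappa$ is a regular extension. It is an extension of $\mathbb Q(\mathbb A^d)$.

**Lemma 2.3.** *In Theorem 2.2, splitness over $\xi$ may be replaced by the existence of a point of the generic fibre over a test field at $\xi$.*

*Proof.* By Nagata and Hironaka we may assume $Z$ is proper over $\mathbb A^d$. The given point extends to a $\kappa'[[\pi]]$-point. Let $z$ be the image of the closed point. Then $\pi\notin\mathfrak m_z^2$, so the fibre $Z_\xi$ is regular, hence smooth, at $z$. The connected component of its smooth locus through $z$ has a $\kappa'$-point. Since $\kappa$ is algebraically closed in $\kappa'$, this component is geometrically integral. ∎

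The next lemma is the standard argument of Ekedahl and Colliot-Thélène [Se, §3.5].

**Lemma 2.4.** *Let $Z$ be an RC variety satisfying* (BM), *and let $\tilde Z\to Z$ be a connected torsor under a finite group $G$. Let $(z_v)$ lie in the Brauer–Manin set, and let $S$ be a finite set of places. Then there is $z\in Z(\mathbb Q)$ such that $\tilde Z_z$ is connected and is isomorphic to $\tilde Z_{z_v}$ over $\mathbb Q_v$ for all $v\in S$.*

*Proof.* Enlarge $S$ so that a finite set of generators of $\mathrm{Br}_{\rm nr}(Z)$ modulo constants vanishes on $Z(\mathbb Q_p)$ for all $p\notin S$. Let $C$ be a conjugacy class of $G$. By Chebotarev, Lang–Weil and Hensel, there are infinitely many primes $p$ with a point of $Z(\mathbb Q_p)$ at which the torsor is unramified with Frobenius in $C$.

Choose such a point for each $C$, at distinct primes outside $S$, and substitute these points into $(z_v)$. The new family still lies in the Brauer–Manin set. Approximate it by $z\in Z(\mathbb Q)$. The isomorphism class of the fibre is locally constant on each $Z(\mathbb Q_v)$. So the Galois group of $\tilde Z_z$ meets every conjugacy class of $G$, and equals $G$ by Jordan's lemma. ∎

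### The contracted product

Let $\Gamma=G/N$, and embed $G$ in $\mathrm{SL}_r(\mathbb Q)$. For a $\Gamma$-torsor $V\to U$, put
$$Z(V)=(\mathrm{SL}_r\times V)/G=\big((\mathrm{SL}_r/N)\times V\big)/\Gamma .$$
The map $Z(V)\to U$ is smooth. Its fibres are homogeneous spaces of $\mathrm{SL}_r$ with geometric stabilisers isomorphic to $N$. The map $\mathrm{SL}_r\times V\to Z(V)$ is a $G$-torsor, which is connected if $V$ is.

Let $F$ be a field, and let $\psi:\mathrm{Gal}_F\to\Gamma$ describe the fibre of $V$ at a point $b\in U(F)$. We shall use the following fact.

**(L)** *If $\psi$ lifts to $\tilde\psi:\mathrm{Gal}_F\to G$, then $Z(V)_b$ has an $F$-point at which the $G$-torsor is given by $\tilde\psi$.*

Indeed, let $T$ be the $G$-torsor of $\tilde\psi$. Then $(\mathrm{SL}_r\times T)/G$ is an $\mathrm{SL}_r$-torsor mapping to $Z(V)_b$, and it has an $F$-point by Hilbert's Theorem 90.

## 3. Descent along covers with rational branch points

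Let $\mathbb Q_\infty$ be the compositum of the cyclotomic $\mathbb Z_\ell$-extensions of $\mathbb Q$, so that $\mathrm{Gal}(\mathbb Q_\infty/\mathbb Q)\cong\hat{\mathbb Z}$.

**Definition 3.1.** A *good family* for $\Gamma$ consists of a dense open set $B\subset\mathbb A^d$ with $d\ge1$, the complement $U\subset\mathbb P^1\times B$ of finitely many sections, and a $\Gamma$-torsor $V\to U$, subject to three conditions.

- **(a)** $V$ is geometrically integral.
- **(b)** There are a point of $U(\mathbb Q((u)))$ and a number field $L\subset\mathbb Q_\infty$ such that the fibre of $V$ at this point becomes trivial over $L((u))$.
- **(c)** Let $\xi\notin B$ be a point of codimension 1 of $\mathbb A^d$, assumed non-rational if $d=1$. Then the generic fibre of $U\to B$ has a point over a test field at $\xi$ at which $V$ is unramified.

If $\Gamma$ acts on $Y$, the *twists* of $Y$ are the varieties $(Y\times T)/\Gamma$, where $T$ is a $\Gamma$-torsor over the ground field.

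**Proposition 3.2.** *Let $\Gamma=\Gamma_1\times\dots\times\Gamma_j$, let $V_i\to U_i$ be a good family for $\Gamma_i$, and put $V=\prod V_i$. Let $\Gamma$ act on an RC variety $Y$ all of whose twists satisfy* (BM). *Then $Z=(Y\times V)/\Gamma$ is RC and satisfies* (BM).

*Proof.* First let $j=1$. The map $Z\to U$ is smooth, and its fibres are twists of $Y$. For $a\in B(\mathbb Q)$, the curve $U_a$ is the complement of finitely many rational points of $\mathbb P^1$. So $Z_a$ satisfies (BM) by case 2 of Theorem 2.2.

Now consider $Z\to\mathbb A^d$. Its generic fibre is RC by [GHS]. Its fibres over points of $B$ are geometrically integral.

Let $\xi$ be as in (c), and take the $\kappa'((\pi))$-point of $U$ given there. An unramified torsor over $\kappa'((\pi))$ comes from $\kappa'$. Hence the fibre of $Z\to U$ at this point is the base change of a twist $Y'$ of $Y$ over $\kappa'$. It therefore has a point over the test field $\kappa'(Y')((\pi))$. Theorem 2.2 and Lemma 2.3 now apply to $Z\to\mathbb A^d$.

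For $j>1$, put $Y_1=(Y\times V_1)/\Gamma_1$ and $\Gamma'=\Gamma_2\times\dots\times\Gamma_j$. A twist of $Y_1$ under $\Gamma'$ has the form $(Y'\times V_1)/\Gamma_1$, where $Y'$ is a twist of $Y$ under $\Gamma'$. The twists of $Y'$ under $\Gamma_1$ are twists of $Y$ under $\Gamma$. By the case $j=1$, all twists of $Y_1$ are RC and satisfy (BM). Apply induction to $Y_1$ and $\Gamma'$. ∎

**Corollary 3.3.** *For $\Gamma$ as in Proposition 3.2, every extension $G$ of $\Gamma$ by a solvable group $N$ is a Galois group over $\mathbb Q$. If* (b) *holds with $L=\mathbb Q$ for each factor, then any finite set of places can be made to split completely.*

*Proof.* Take $Y=\mathrm{SL}_r/N$. By Theorem 2.1 and Proposition 3.2, $Z=Z(V)$ is RC and satisfies (BM). By (a), the $G$-torsor $\tilde Z=\mathrm{SL}_r\times V$ is connected.

By (b), $\prod U_i$ has a $\mathbb Q((u))$-point whose homomorphism to $\Gamma$ factors through $\hat{\mathbb Z}$. This homomorphism lifts to $G$, so $Z$ has a $\mathbb Q((u))$-point by (L). By properness, a smooth compactification $Z^c$ has a rational point $z_0$.

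For each $v$, choose $z_v\in Z(\mathbb Q_v)$ so close to $z_0$ that finitely many generators of $\mathrm{Br}(Z^c)$ modulo constants take the same values at both points. Then $(z_v)$ lies in the Brauer–Manin set, and Lemma 2.4 gives a field with Galois group $G$.

If $L=\mathbb Q$ for each factor, then $\tilde Z$ itself has a $\mathbb Q((u))$-point. Choose a smooth compactification $\tilde Z^c$ mapping to $Z^c$, and take for $z_0$ the image of a rational point of $\tilde Z^c$. Each $z_v$ can then be chosen in the image of $\tilde Z(\mathbb Q_v)$, so that $\tilde Z_{z_v}$ is trivial. ∎

It remains, for Theorem A, to construct good families.

## 4. Symmetric groups

**Proposition 4.1.** *For $n\ge2$, the group $S_n$ has a good family with $L=\mathbb Q$.*

*Proof.* Take $B=\mathbb A^{n-1}$, so that (c) is vacuous. Put
$$P_a(x)=n\int_0^x(y-a_1)\cdots(y-a_{n-1})\,dy,\qquad U=\{(t,a)\in\mathbb A^1\times B:\ t\ne P_a(a_i)\text{ for all }i\}.$$
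On $U$ the monic polynomial $P_a(x)-t$ is separable. Let $V\to U$ be the torsor of orderings of its roots.

(a) For some $a\in B(\bar{\mathbb Q})$ we have $P_a=x^n-x$, which has $n-1$ distinct critical values. The monodromy over this line is transitive and generated by transpositions, so it is $S_n$. Hence $V$ is geometrically connected. It is also smooth.

(b) Let $f=\prod_{j=1}^n(x-u^j)$. The coefficient of $x^i$ has $u$-adic valuation $(n-i)(n-i+1)/2$, a strictly convex function of $i$. So the Newton polygon of $f'$ has $n-1$ sides of length 1, and $f'$ has all its roots $a_1,\dots,a_{n-1}$ in $\mathbb Q((u))$. Then $f=P_a-t$ with $t=-f(0)$. The roots of $f$ give a $\mathbb Q((u))$-point of $V$. ∎

## 5. Alternating groups of degree in $\mathcal N$

**Proposition 5.1.** *For $n\in\mathcal N$, the group $A_n$ has a good family with $d=1$. For $n=5,9,13$ one can take $L=\mathbb Q$.*

Write $n=2m+1$ and $m=2e$. Thus $m$ is a power of 2 or twice a power of 3. We work over $k=\mathbb Q(\lambda)$.

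### 5.1. The cover

Put
$$h=\frac{e^2(1+\lambda)^2-\lambda}{4e^2\lambda(1+\lambda)},\qquad (y_1,y_2,y_3)=\big(\lambda h,\ h,\ -e(1+\lambda)h\big),\qquad c_i=2-y_i-y_i^{-1}.$$
Then
$$e(y_1+y_2)+y_3=0,\qquad e(y_1^{-1}+y_2^{-1})+y_3^{-1}=4e.\tag{1}$$
The $y_i$ are non-constant, and
$$e(c_1+c_2)+c_3=2,\qquad c_i(c_i-4)=(y_i-y_i^{-1})^2\ne0.\tag{2}$$
At $\lambda=0$ we have
$$c_1=-\tfrac94+O(\lambda),\qquad c_2=-\tfrac1{4\lambda}+O(1).\tag{3}$$

Define
$$q(w)=ec_1w^2-2w+ec_2,\qquad P(w)=(w+1)\,q(w)^m=P_0(w^2)+wP_1(w^2).$$
We have $q(1)=-c_3$ and $q(-1)=4-c_3$. The discriminant $4(1-e^2c_1c_2)$ of $q$ has a simple pole at $\lambda=0$, so it is not a square in $\bar{\mathbb Q}(\lambda)$.

The polynomials $P_0$ and $P_1$ have degree $m$. Their leading and constant coefficients are
$$P_0:\ \ e^mc_1^{m-1}(c_1-4),\ \ (ec_2)^m;\qquad\quad P_1:\ \ (ec_1)^m,\ \ e^mc_2^{m-1}(c_2-4).\tag{4}$$
By (2), these four elements and $q(1)q(-1)$ are non-zero squares in $k$. The parameters were chosen for this purpose.

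Since $q(w)-q(-w)=-4w$ and $q(0)q(1)\ne0$, the polynomials $P(w)$ and $P(-w)$ are coprime. So $s=\varphi(w)=P(w)/P(-w)$ has degree $n$, and $\varphi(-w)=1/\varphi(w)$. With $x=w^2$ and $t=\big(\frac{s+1}{s-1}\big)^2$, it descends to the degree $n$ map
$$t=f(x)=\frac{P_0(x)^2}{x\,P_1(x)^2}.$$
For $s\ne\pm1$ in an extension of $k$, the fibre of $f$ over $t(s)$ is isomorphic to the fibre of $\varphi$ over $s$.

### 5.2. A degenerate fibre

Let $\eta=\sqrt{-1}$ if $m$ is a power of 2, and $\eta=\sqrt{-3}$ otherwise. Put $L_1=\mathbb Q(\eta,\zeta_m)$ and $L=L_1\cap\mathbb R$. Then $L=\mathbb Q(\zeta_m+\zeta_m^{-1})\subset\mathbb Q_\infty$, and $L=\mathbb Q$ for $m=2,4,6$. This is the only use of the hypothesis $n\in\mathcal N$, apart from $m$ being even.

By (3), $c_1/c_2$ is a uniformiser of $\mathbb Q((\lambda))$. Embed this field in $\mathbb Q((u))$ by $c_1/c_2\mapsto-u^2/\eta^2$. Then
$$q(w)/(ec_1)=w^2+pw-\eta^2u^{-2},\qquad p=p_0+O(u^2),\qquad p_0=8/(9e).$$

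Fix $s\in\bar{\mathbb Q}\setminus\{0,-1\}$. We solve $P(w)=sP(-w)$ by rescaling and reducing modulo $u$.

- For integral $w$, the equation reduces to $1+w=s(1-w)$, which has one simple root.
- For $w=\pm\eta/u+z$ with $z$ integral, it reduces, for either sign, to $(2z+p_0)^m+s(2z-p_0)^m=0$. This has $m$ simple roots.

Hensel's lemma gives $n$ distinct solutions.

Taking $s=1$ shows that $P_1$ is separable. The substitution $\lambda\mapsto1/\lambda$ exchanges $c_1$ and $c_2$, so it takes $P(w)$ to $w^nP(1/w)$. Hence $P_0$ is separable too.

Now take $s=-\alpha^m$, where $\alpha\in\mathbb Q(\eta)$ has norm 1 and is not a root of unity. Then $t_0=t(s)$ lies in $\mathbb Q$. The reduced roots $z$ satisfy $(2z+p_0)/(2z-p_0)=\alpha\zeta_m^j$, so all $n$ solutions $w$ lie in $L_1((u))$.

Since $\bar s=1/s$, the map $w\mapsto-\bar w$ permutes the solutions. The number $\eta$ and all the reduced roots are purely imaginary, so this map fixes each solution. Hence every $x=w^2$ lies in $L((u))$.

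The group $\mathrm{Gal}(L_1/\mathbb Q(\eta))$ maps onto $\mathrm{Gal}(L/\mathbb Q)$. It fixes the integral solution and acts in the same way on the two sets of $m$ solutions. So it acts by even permutations. We have shown:

**(F)** *The fibre of $f$ over $t_0$ is étale over $\mathbb Q((u))$, has square discriminant, and splits over $L((u))$.*

### 5.3. The branch points

Over $t=0$ and $t=\infty$, the map $f$ has ramification type $(2,\dots,2,1)$. Over $t=1$, which corresponds to $s=0$, it has type $(m,m,1)$. We claim that the discriminant of $f$ is a square in the completion at each of these three points.

Over $F=k((t))$, the fibre algebra is $F\times E[z]/(z^2-tx)$, where $E=F[x]/(P_0)$. Up to squares its discriminant is $N_{E/F}(tx)$. This is a square by (4), as $m$ is even. The point $t=\infty$ is treated in the same way, using $1/t$ and $P_1$.

At $t=1$ the completion is $F=k((s))$. From $s=\frac{1+w}{1-w}\big(q(w)/q(-w)\big)^m$ we obtain the fibre algebra
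$$F\times E'[z]\Big/\Big(z^m-s\,\frac{1-w}{1+w}\Big),\qquad E'=F[w]/(q).\tag{5}$$
Up to squares its discriminant is $N_{E'/F}\big(s\frac{1-w}{1+w}\big)=s^2q(1)/q(-1)$, which is a square. This proves the claim. The local change of coordinate used here converges near each root of $q$. So (5) also holds over any complete discretely valued field $F\supset k$, for all sufficiently small $s\in F^\times$.

The three points contribute $m+m+(2m-2)$ to the total ramification $2n-2=4m$. There are therefore two possibilities.

- There are two further geometric branch points, each with a transposition as inertia. The discriminant double cover $W\to\mathbb P^1$ then has genus 0, and has two $k$-points over each of $0,1,\infty$. So $W\cong\mathbb P^1_k$. The $A_n$-torsor over $W$ is unramified outside these six points.
- There is one further branch point, necessarily $k$-rational, whose inertia is a 3-cycle or a double transposition. The discriminant cover is then unramified and has a $k$-point, so it is trivial. Let $W\cong\mathbb P^1_k$ be one of its components.

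In either case we get an $A_n$-torsor over the complement of finitely many $k$-points of $W\cong\mathbb P^1_k$. Spread it out to $V\to U$ over a dense open set $B\subset\mathbb A^1$.

A value of $t$ whose fibre is étale with square discriminant lifts to $U$. So (F) gives condition (b).

### 5.4. Condition (a)

The geometric monodromy group of $f$ is transitive and contains an element of type $(m,m,1)$. A block containing the fixed point of this element has size $1$, $m+1$ or $n$. Since $m+1\nmid n$, the group is primitive.

By §5.3 it contains a non-trivial element moving at most four points. For $n\ge9$ it therefore contains $A_n$, by Jordan's theorem [DM, §3.3].

For $n=5$, consider the monodromy group of $V\to U$ over $\bar{\mathbb Q}$. Its order is divisible by 5. It is also divisible by 4, because the second factor of (5) is a field of degree 4 over $\bar{\mathbb Q}(\lambda)((s))$. No proper subgroup of $A_5$ has order divisible by 20. This proves (a).

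### 5.5. Condition (c)

Let $\xi$ be a non-rational closed point of the $\lambda$-line, with completion $F=\kappa((\pi))$. Congruences below are modulo $\pi$. The residue of $\lambda$ is irrational. So $\lambda$ and $1+\lambda$ are units, and the $y_i$ are integral. Scale $q$ to be primitive, and let $\bar q$ be its reduction, viewed as a binary quadratic form.

*Case 1: $\bar q$ has two distinct roots in $\mathbb P^1(\bar\kappa)$, neither equal to $\pm1$.* Then $E'/F$ is unramified and $(1-w)/(1+w)$ is a unit. Take $s=\pi^{mj}$ with $j$ large. The algebra (5) is unramified and has square discriminant, as required.

If $h\equiv0$, then $\bar q$ is proportional to $w^2+\lambda$, so we are in Case 1.

*Case 2: all other $\xi$.* Now $h$ is a unit, the $c_i$ are integral, and $q$ is already primitive. At least one of the following holds:

- (i) $e^2c_1c_2\equiv1$, so $\bar q$ has a double root;
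- (ii) $y_3\equiv-1$, so $\bar q(-1)=0$;
- (iii) $y_3\equiv1$, so $\bar q(1)=0$.

The elements $c_1,c_2$ are units. This is clear in (i). In (ii) and (iii), a congruence $c_i\equiv0$ with $i\in\{1,2\}$ would give $y_i\equiv1$ and $y_3/y_i\equiv\pm1$. That is impossible, since the residue of $\lambda$ is irrational.

Next, (i) cannot hold together with (ii) or (iii). Otherwise $\bar q$ has the double root $\pm1$, so $c_1\equiv c_2$. Since $\lambda\not\equiv1$, this gives $y_1y_2\equiv1$. Then (1) gives $y_3^{-1}-y_3\equiv4e$, contradicting $y_3\equiv\pm1$.

So in the three cases the reduction $\bar P$ is, up to a constant,
$$(w+1)(w-a)^{2m},\qquad (w+1)^{m+1}(w-a)^m,\qquad (w^2-1)(w-1)^{m-1}(w-a)^m,$$
with $a\neq0,\pm1$.

Let $s$ be an indeterminate. In the first two cases, $\bar P(w)-s\bar P(-w)$ is irreducible of degree $n$ over $\bar\kappa(s)$. In the third, it is $w^2-1$ times an irreducible polynomial of degree $n-2$. In each case it is separable.

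Its inertia at $s=0$ has cycle type $(2m,1)$, $(m+1,m)$ or $(m,m-1,1,1)$. Each of these is odd. So its discriminant $\Delta$ has odd order at $s=0$, and $\kappa'=\kappa(s,\sqrt\Delta)$ is regular over $\kappa$. Over the test field $\kappa'((\pi))$, the fibre of $f$ over $t(s)$ is unramified with square discriminant. This proves (c), and Proposition 5.1. ∎

Theorem A follows from Corollary 3.3 and Propositions 4.1 and 5.1.

## 6. Arbitrary alternating composition factors

Here we allow irrational branch points, but require the inertia groups to have order prime to that of the solvable kernel.

**Lemma 6.1.** *Let $n\ge5$, and let $T_0$ be an $S_n$-torsor over a field $E$ of characteristic 0. There are an open set $U_0\subset\mathbb A^1_E$ containing 0 and an $S_n$-torsor $\mathcal T\to U_0$ with fibre $T_0$ at 0, geometric monodromy group $A_n$, and inertia groups of order 1 or 3.*

*Proof.* For odd $n$ we use Mestre's theorem ([Me]; see also [Se, §9.3]). It says that for every $P\in E[x]$ in a dense Zariski open set of monic polynomials of degree $n$, there is $Q\in E[x]$ of degree $<n$ such that $P-tQ$ has Galois group $A_n$ over $\bar E(t)$, with all non-trivial inertia groups generated by 3-cycles.

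Let $\mathcal A$ be the degree $n$ étale algebra of $T_0$. Characteristic polynomials of elements of $\mathcal A$ are Zariski dense among monic polynomials. So we can take $P$ with $E[x]/(P)\cong\mathcal A$.

For even $n$, apply this to $\mathcal A\times E$. The cover $t=P(x)/Q(x)$ has a rational point $x_0$ over $t=0$. Pull the cover back to the $x$-line and remove the diagonal. The result has degree $n$ and fibre $\mathcal A$ at $x_0$. Its geometric monodromy group is the point stabiliser $A_n\subset A_{n+1}$, and its inertia groups are subgroups of the previous ones. Translate $x_0$ to 0. ∎

**Lemma 6.2.** *Let $\kappa$ have characteristic 0, and let $\psi:\mathrm{Gal}_{\kappa((\pi))}\to G/N$ map inertia to a group of order prime to $|N|$. Then $\psi$ lifts to $G$ over $\kappa'((\pi))$ for some regular extension $\kappa'/\kappa$.*

*Proof.* A compatible system of roots of $\pi$ gives $\mathrm{Gal}_{\kappa((\pi))}=\hat{\mathbb Z}(1)\rtimes\mathrm{Gal}_\kappa$. Replacing $G$ by a subgroup, assume that $\psi$ is onto. Then $C=\psi(\hat{\mathbb Z}(1))$ is cyclic and normal in $G/N$.

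By Schur–Zassenhaus, $C$ lifts isomorphically to a subgroup $\tilde C\subset G$, and all such lifts are conjugate under $N$. Hence the normaliser $D$ of $\tilde C$ maps onto $G/N$. Let $\iota:\hat{\mathbb Z}(1)\to\tilde C$ be the lift of $\psi$ on inertia.

Let $T$ be the torsor over $\kappa$ defined by $\psi|_{\mathrm{Gal}_\kappa}$. Let $\kappa'$ be the function field of the geometrically integral variety $(\mathrm{SL}_r\times T)/D$. The $D$-torsor $\mathrm{SL}_r\times T$ gives a lift $\theta:\mathrm{Gal}_{\kappa'}\to D$ of the restriction of $\psi$.

For $\sigma\in\mathrm{Gal}_{\kappa'}$ and $\zeta\in\hat{\mathbb Z}(1)$, the elements $\theta(\sigma)\iota(\zeta)\theta(\sigma)^{-1}$ and $\iota(\sigma\zeta)$ lie in $\tilde C$ and have the same image in $C$. So they are equal, and $(\iota,\theta)$ is the required lift. ∎

**Proposition 6.3.** *Let $M$ be a normal subgroup of a finite group $G$, and let $\rho:\mathrm{Gal}_{\mathbb Q}\to G$ be a homomorphism that is surjective modulo $M$. Assume one of the following.*

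1. *$M$ is solvable.*
2. *$M$ contains a solvable normal subgroup $N$ of $G$, of order prime to 3, with $M/N\cong A_n^b$ and $n\ge5$. Moreover $G$ acts on $M/N$ through $S_n\wr S_b$, transitively on the factors.*

*Then for any finite set $S$ of places there is a surjection $\mathrm{Gal}_{\mathbb Q}\to G$ that is locally conjugate to $\rho$ at each place of $S$.*

*Proof.* In case 1, let $V$ be the connected $G/M$-torsor over $\mathbb Q$ given by $\rho$. Then $Z(V)$ satisfies (BM) by Theorem 2.1. By (L) it has a rational point at which the $G$-torsor is $\rho$. Apply Lemma 2.4.

In case 2, let $T$ be the $G/N$-torsor given by $\rho$. Twisting $M/N$ by $T$ gives a finite étale group scheme $\mathbf M\subset\mathrm{Aut}(T)$. Galois permutes its $b$ simple factors transitively. So $\mathbf M=R_{E/\mathbb Q}\mathbf A$, where $[E:\mathbb Q]=b$ and $\mathbf A$ is the twist of $A_n$ by an $S_n$-torsor $T_0$ over $E$.

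Take $\mathcal T\to U_0$ from Lemma 6.1. The scheme $\mathrm{Isom}(T_0,\mathcal T)$ has two geometric components, and has an $E$-point over 0. The component $V_0$ through this point is a geometrically connected $\mathbf A$-torsor over $U_0$. Put
$$U=R_{E/\mathbb Q}U_0\subset\mathbb A^b,\qquad V=(R_{E/\mathbb Q}V_0)\times^{\mathbf M}T .$$
Then $V\to U$ is a $G/N$-torsor with fibre $T$ at the origin.

Over $\bar{\mathbb Q}$, the Weil restriction is the product of the $b$ conjugates of $V_0\to U_0$. So $V$ has geometric monodromy group $M/N$, and its inertia groups along divisors of $\mathbb A^b$ have order 1 or 3. Since $\rho$ is surjective modulo $M$, the torsor $V$ is connected.

By Lemma 6.2 and (L), the generic fibre of $Z(V)\to\mathbb A^b$ has a point over a test field at every point of codimension 1. Theorems 2.1 and 2.2, with Lemma 2.3, show that $Z(V)$ is RC and satisfies (BM). By (L) it has a rational point over the origin at which the $G$-torsor is $\rho$. Apply Lemma 2.4. ∎

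**Proof of Theorem C.** Apply case 2 with $M=G$, $b=1$ and $\rho$ trivial. ∎

**Proof of Theorem B.** We use induction on $|G|$, keeping $\Gamma$ fixed. If $K$ is solvable, Theorem A applies to $G$.

Otherwise let $N=K\cap\Phi(G)$, where $\Phi(G)$ is the Frattini subgroup. Then $N$ is nilpotent, so $N\ne K$. It is normal in $K$, so its order is prime to 3. Choose $N\subset M\subset K$ with $M/N$ a minimal normal subgroup of $G/N$. We find a proper subgroup $H\subset G$ such that $HM=G$ and $H\cap M$ is solvable of order prime to 3.

- If $M/N$ is abelian, then $M$ is solvable of order prime to 3. Since $M\not\subset\Phi(G)$, some maximal subgroup $H$ does not contain $M$.
- Otherwise $M/N\cong A_n^b$ with $n\ne6$, and $\mathrm{Aut}(M/N)=S_n\wr S_b$. The subgroup $\langle(1\,2)\rangle\wr S_b$ is a complement to $A_n^b$. Its preimage $H$ in $G$ satisfies $HM=G$ and $H\cap M=N$.

In both cases $H/(H\cap K)\cong G/K$ and $(H\cap K)/(H\cap M)\cong K/M$. So $H$ and $H\cap K$ satisfy the hypotheses of the theorem. By induction there is a surjection $\rho:\mathrm{Gal}_{\mathbb Q}\to H$. Proposition 6.3 now gives a surjection onto $G$. ∎

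**Proof of the Complement.** The assertion about split places holds in Theorem A by Corollary 3.3. Proposition 6.3 preserves it at each step of the induction above.

If $G$ satisfies the hypotheses of Theorem B, so does every power $G^j$. So $\mathbb Q$ has arbitrarily many pairwise linearly disjoint $G$-extensions. A number field $E$ has finitely many subfields, so one of these extensions meets $E$ only in $\mathbb Q$. Its compositum with $E$ has group $G$ over $E$. ∎
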